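# On a combinatorial problem of Garrabrant and Pak

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $a_n$ be a multiple sum of products of binomial coefficients with positive weights, and let $\rho<\infty$ be the radius of convergence of $f(t)=\sum a_nt^n$. Suppose that the branches of $f$ at $t=0$ involve only powers of $\log t$ with exponent less than $h$. We prove that
$$\limsup_{n\to\infty}a_n\rho^nn^{h/2}>0.$$
The exponent is sharp for every $h$. In particular, the Catalan numbers are neither such a sum nor the diagonal of an $\mathbb N$-rational function, as Garrabrant and Pak conjectured.

## 1. Stating the problem

Schmidt's numbers $c_k^{(r)}$ are defined in [Sc] by
$$\sum_{k=0}^n\binom nk^r\binom{n+k}k^r=\sum_{k=0}^n\binom nk\binom{n+k}kc_k^{(r)}.\tag{1}$$
Inverting (1) expresses $\binom{2n}nc_n^{(r)}$ as an alternating sum whose kernel consists of the ballot numbers $d_{n,k}=\binom{2n}{n-k}-\binom{2n}{n-k-1}$. Zudilin [Zu], following work of Schmidt and Strehl [St] on $r=2,3$, proved that every $c_n^{(r)}$ is an integer. He did so by finding formulae free of both signs and denominators, such as
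$$c_n^{(3)}=\sum_j\binom{2j}j^2\binom{2j}{n-j}\binom nj^2.$$
Which sequences have a formula of this kind? The question is already difficult for $d_{n,0}$.

Throughout, $\binom ab=0$ unless $0\le b\le a$. A *positive binomial sum* is a finite sum of sequences
$$a_n=\sum_{k\in\mathbb Z^m}w_0w_1^{k_1}\cdots w_m^{k_m}\prod_{i=1}^s\binom{A_i(n,k)}{B_i(n,k)},\qquad n=0,1,2,\dots.\tag{2}$$
Here $A_i,B_i$ are affine forms with integer coefficients, the $w_j$ are positive reals, and only finitely many terms are non-zero for each $n$. Linear conditions on $k$ can be imposed by factors $\binom A0$ and $\binom0A$.

**Problem 1** (Garrabrant and Pak [GP]). *Do the Catalan numbers*
$$C_n=\frac1{n+1}\binom{2n}n=\binom{2n}n-\binom{2n}{n-1}$$
*form a positive binomial sum?*

Garrabrant and Pak showed that three classes of sequences coincide: the unweighted sums (2), the numbers of tilings of a strip by finitely many tiles of possibly irrational length, and the diagonals of $\mathbb N$-rational functions. (They use the convention $\binom{-1}0=1$, which we recover by adding $\binom0{a+1}\binom0b$ to $\binom ab$.) They conjectured in 2014 that $C_n$ is not in this class; see also Pak's ICM survey [Pa]. As far as I know, the conjecture has remained open.

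They also showed why the usual tests fail. Positive binomial sums can agree with $C_n$ modulo any given integer, and they can be asymptotic to $\lambda C_n$ with $\lambda$ arbitrarily close to $1$. When signs are allowed, binomial sums give all diagonals of rational functions [BLS]. For rational series in one variable, the effect of forbidding subtraction is described by the theorems of Berstel and Soittola [So].

We answer Problem 1 by a general lower bound (Theorem 1), which follows from a sharp statement about monodromy (Theorem 2).

**Theorem 1.** *The answer to Problem 1 is negative. More generally, let $a_n$ be a positive binomial sum with infinitely many non-zero terms, and let $\rho$ be the radius of convergence of $f(t)=\sum a_nt^n$.*

(a) *If $f$ is algebraic, then $\limsup a_n\rho^n\sqrt n>0$.*

(b) *Suppose that for all large $n$*
$$p_0(n)a_n+p_1(n)a_{n-1}+\dots+p_J(n)a_{n-J}=0,\tag{3}$$
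*where $p_j\in\mathbb C[n]$ and $p_0\ne0$. Let $h\ge1$ be an integer such that each class modulo $\mathbb Z$ contains at most $h$ roots of $p_0$, counted with multiplicity. Then $\limsup a_n\rho^nn^{h/2}>0$.*

Part (a) excludes the Catalan, Motzkin, Schröder and Fuss–Catalan numbers, which have order $\rho^{-n}n^{-3/2}$. It also excludes the numbers of rooted planar maps, which have order $12^nn^{-5/2}$. By specialization, there is no two-parameter formula of type (2) for the ballot numbers, or for the super Catalan numbers $\frac{(2m)!\,(2n)!}{m!\,n!\,(m+n)!}$.

Part (b) does not require algebraicity. The Baxter numbers have order $8^nn^{-4}$ and satisfy (3) with $p_0=(n+2)(n+3)$ [CGHK], so they are not a positive binomial sum either.

One can also read (b) as a restriction on recurrences. Put $\mu=3+2\sqrt2$. The numbers $\binom nk\binom{n+k}k$ have maximum of order $\mu^n/n$ and sum of order $\mu^n/\sqrt n$. Hence the left-hand side of (1) has $\rho=\mu^{-r}$ and is $O(\rho^{-n}n^{-(2r-1)/2})$. For $r\ge2$, every recurrence (3) for it therefore has $\deg p_0\ge2r-1$. Apéry's recurrence, with $r=2$ and $p_0=n^3$, attains this bound.

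## 2. Positive preliminaries

We shall see that the generating function $f$ of a positive binomial sum is a sum of periods of rational differential forms. It therefore satisfies a linear differential equation with regular singularities [De1]. Near $t=0$, each analytic continuation of $f$ is a finite sum of terms $t^\lambda(\log t)^j\varphi(t)$ with $\varphi$ holomorphic. Let $h(f)$ be the least positive integer such that only exponents $j<h(f)$ occur in all these continuations.

**Theorem 2.** *Let $a_n$ be a positive binomial sum with infinitely many non-zero terms. Then the radius of convergence $\rho$ of $f(t)=\sum a_nt^n$ is finite and positive, and*
$$\limsup_{n\to\infty}a_n\rho^nn^{h(f)/2}>0.$$

The sequence $a_n=\binom{2n}n^h$ has $h(f)=h$ and $a_n\rho^n\sim(\pi n)^{-h/2}$. Thus the exponent cannot be lowered for any $h$.

The proof follows one cycle of integration from $t=0$ to $t=\rho$. The logarithms at $0$ give an upper bound for the relevant Hodge weights (Section 3). Fast decay of $a_n\rho^n$ gives a lower bound for the weights of the part of the cycle that ramifies at $\rho$ (Section 4). The lower bound needs decay for a whole family of integrals over the cycle, and positivity supplies it (Lemma 2).

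We begin with a normal form. Let $P_1,\dots,P_s$ be Laurent polynomials in $z=(z_1,\dots,z_d)$ with positive coefficients. List the terms of all of them as $v_1z^{e_1},\dots,v_Mz^{e_M}$. For positive integers $r_i$, expansion in powers of the $P_i$ gives
$$[z^e]\prod_{i=1}^s(1-P_i)^{-r_i}=\sum_{\substack{x\in\mathbb Z_{\ge0}^M\\ \sum x_je_j=e}}\ \prod_{j=1}^M\frac{v_j^{x_j}}{x_j!}\ \prod_{i=1}^s\frac{(X_i+r_i-1)!}{(r_i-1)!},\tag{4}$$
where $X_i$ is the sum of the $x_j$ belonging to the terms of $P_i$.

**Lemma 1.** *Up to a polynomial, the generating function of a positive binomial sum is a finite sum of series*
$$C\,t^{n_0}\sum_{n\ge0}t^{qn}\,[z^{c+nb}]\prod_{i=1}^s(1-P_i)^{-r_i}.\tag{5}$$
*In each series $C>0$, $n_0\ge0$, $q\ge1$, $d\ge1$, $b,c\in\mathbb Z^d$, and:*

(i) *some $\xi\in\mathbb Z^d$ satisfies $\langle\xi,e_j\rangle>0$ for all $j$;*

(ii) *$b=\sum y_je_j$ with all $y_j$ positive and rational;*

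(iii) *the $e_j$ generate the group $\mathbb Z^d$.*

*Proof.* Take a sum (2) that is not identically zero, and put
$$x=(n,B_1,A_1-B_1,\dots,B_s,A_s-B_s).$$
The map $(n,k)\mapsto x$ is injective, since otherwise some $n$ would have infinitely many non-zero terms. Hence the weight in (2) can be written as $C\prod v_j^{x_j}$ with $v_j>0$. The non-zero terms are exactly those with $x\ge0$.

The image of this map is defined by linear equations and congruences. Write each congruence as $\ell(x)\equiv c'\pmod{q'}$, where $\ell$ has non-negative coefficients and $0\le c'<q'$. Replace it by $\ell(x)-q'x'=c'$, with a new variable $x'\ge0$ of weight $1$. Together with $x_1=n$, our equations take the form $\sum x_je_j=c+nb$, where $b\ne0$.

By (4), we obtain a series (5) with $n_0=0$ and $q=r_i=1$. It has a two-term $P_i$ for each binomial coefficient and a one-term $P_i$ for each remaining variable. The sums are finite, so there is no non-trivial relation $\sum x_je_j=0$ with $x\ge0$. Gordan's theorem gives (i).

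Next consider the rational cone
$$\Bigl\{(y,n)\ge0:\ \sum y_je_j=nb\Bigr\}.$$
If no coordinate $y_j$ vanishes identically on it, it contains a rational point with all $y_j>0$. At that point $n>0$ by (i), so (ii) holds.

Otherwise some $x_j$ is bounded on the polyhedron $\{(x,n)\ge0:\sum x_je_j=c+nb\}$, because this polyhedron is the sum of a polytope and our cone. Write $P_i=P_i'+v_jz^{e_j}$ and expand
$$(1-P_i)^{-r_i}=\sum_{l\ge0}\binom{l+r_i-1}l v_j^lz^{le_j}(1-P_i')^{-r_i-l}.$$
Only finitely many $l$ contribute. Each gives a series of the same kind with smaller $M$, and we repeat the argument. If $M$ reaches $0$, the series is a polynomial, since $b\ne0$.

Finally, let $\Lambda$ be the group generated by the $e_j$. By (ii), $b$ has a finite order $q$ modulo $\Lambda$. The integers $n$ with $c+nb\in\Lambda$, if there are any, form one class $n_0$ modulo $q$, with $0\le n_0<q$. Replacing $\mathbb Z^d,c,b$ by $\Lambda,\ c+n_0b,\ qb$ gives (iii). $\square$

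Fix a series (5) and put
$$Q_0=1-t^qz^{-b},\qquad Q_i=1-P_i\quad(1\le i\le s).$$
Choose an integer $K$ with $qK>\langle\xi,b\rangle$, and substitute
$$t=u^K,\qquad z_j=u^{\xi_j}y_j.\tag{6}$$
Every $Q_i$ then lies in $1+u\,\mathbb R[u,y_1^{\pm1},\dots,y_d^{\pm1}]$. So for small $t\ne0$ all our geometric series converge absolutely on the torus
$$T_t=\{z:\ |z_j|=|t|^{\xi_j/K},\ 1\le j\le d\}.$$
For $e\in\mathbb Z^d$ and $\kappa=(\kappa_0,\dots,\kappa_s)\in\mathbb Z_{\ge0}^{s+1}$, put $|\kappa|=\sum\kappa_i$ and
$$\omega_{e,\kappa}=\frac1{(2\pi i)^d}\,\frac{z^{-e}}{Q_0^{1+\kappa_0}\cdots Q_s^{1+\kappa_s}}\,\frac{dz_1\wedge\dots\wedge dz_d}{z_1\cdots z_d}.$$
Termwise integration gives
$$\int_{T_t}\omega_{e,\kappa}=\sum_{n\ge0}\binom{n+\kappa_0}n\,t^{qn}\,[z^{e+nb}]\prod_{i=1}^sQ_i^{-1-\kappa_i}.\tag{7}$$
The series (5) is $Ct^{n_0}$ times the case $e=c$, $\kappa=(0,r_1-1,\dots,r_s-1)$. In particular, its radius of convergence is positive.

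**Lemma 2.** *The series* (5) *has a finite radius of convergence. If its coefficient of $t^n$ is $o(\rho^{-n}n^{-h/2})$ for some $\rho>0$, then for all $e,\kappa$ the coefficient of $t^n$ in* (7) *is $o(\rho^{-n}n^{|\kappa|-h/2})$.*

*Proof.* Apart from the factor $v^x=\prod v_j^{x_j}$, the summand of (4) is non-decreasing in every $x_j$ and every $r_i$. Raising $r_i$ by one multiplies it by $(X_i+r_i)/r_i$. When $\sum x_je_j=e+nb$, this factor is $O(n+1)$ by (i). With $R=\prod_{i\ge1}Q_i^{-r_i}$, the coefficient of $t^{qn}$ in (7) is therefore
$$O\bigl((n+1)^{|\kappa|}\,[z^{e+nb}]R\bigr).$$

By (ii) and (iii), there are integers $l\ge1$ and $m_j\ge0$ with $c-e+lb=\sum m_je_j$. Applying the injection $x\mapsto x+m$ to (4), we obtain
$$[z^{e+nb}]R\le v^{-m}\,[z^{c+(n+l)b}]R.\tag{8}$$
This proves the second assertion.

The case $e=0$, $n=0$ of (8) shows that (5) has a non-zero coefficient. Iterating the case $e=c$ then bounds a subsequence of its coefficients from below by a geometric progression. This proves the first assertion. $\square$

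## 3. Weights at the origin

Let $S$ be the complement of a finite set in $\mathbb C$. By a *variation* we mean an admissible, graded-polarizable variation of mixed $\mathbb Q$-Hodge structure on $S$. We collect the standard facts we need.

**Proposition 1** ([De2], [Sch], [SZ], [Ka]).

(a) *Variations form an abelian category with tensor products and duals. After shrinking $S$, the cohomology groups of the fibres of an algebraic family, with or without compact supports, form variations.*

(b) *For a variation $\mathbf E$, the local system $\operatorname{Gr}^W\mathbf E$ is semisimple. The monodromy invariants of $\mathbf E$ form a constant subvariation.*

(c) *At a puncture $x$, the nearby fibre $\psi_x\mathbf E$ carries a limit mixed Hodge structure. The functor $\psi_x$ is exact and respects tensor products and duals. The semisimple part of the local monodromy is an automorphism of finite order of this structure. The logarithm $N$ of the unipotent part is a morphism $\psi_x\mathbf E\to\psi_x\mathbf E(-1)$.*

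(d) *If $\mathbf E$ is pure of weight $w$, the weight filtration of $\psi_x\mathbf E$ is the monodromy filtration of $N$ centred at $w$. In particular, the weight $w-j$, with $j\ge0$, can occur only if $N^j\neq0$, and*
$$\ker N\ \text{has weights}\le w,\qquad\ker N\cap\operatorname{im}N\ \text{has weights}\le w-1.\tag{9}$$

The bounds (9) hold for every variation of weights at most $w$. To see this, filter the two subspaces by the substructures $\psi_xW_j\mathbf E$. Each graded piece embeds in the kernel of $N$ on $\psi_x\operatorname{Gr}^W_j\mathbf E$. For $\ker N\cap\operatorname{im}N$, the piece with $j=w$ also lies in the image of $N$ there.

The next lemma is a variant, at a puncture, of the normality theorem of Deligne and André [An]. We assume that $0\notin S$.

**Lemma 3.** *Let $\mathbf H$ be a variation and $E$ a mixed Hodge substructure of $\psi_0\mathbf H$. Then the local subsystem generated by $E$ is a subvariation.*

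*Proof.* Let $\mathbf E$ be a subvariation of least rank with $E\subset\psi_0\mathbf E$, and put $\mathbf G=\operatorname{Gr}^W\mathbf E$. By Proposition 1(b),(c), the maps of local systems $\mathbf E\to\mathbf G$ form a mixed Hodge structure, and restriction to $E$ is a morphism from it to $\operatorname{Hom}(E,\psi_0\mathbf G)$. Let $I$ be the kernel of this morphism.

Suppose that $E$ does not generate $\mathbf E$. Then $E$ maps to zero in some simple quotient of the local system $\mathbf E$. That quotient embeds in the semisimple local system $\mathbf G$, so $I\ne0$. The kernel of the evaluation morphism $\mathbf E\to I^\vee\otimes\mathbf G$ is now a smaller subvariation whose limit contains $E$, a contradiction. $\square$

Return to the function $f$ of Theorem 2. Discarding the polynomial in Lemma 1 changes neither $\rho$ nor $h(f)$. So assume that $f$ is a sum of series (5). To each summand attach the family
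$$U_t=\{z\in(\mathbb C^*)^d:\ Q_0Q_1\cdots Q_s\ne0\}.$$
Choose $S$, omitting $0$ and $\rho$, so that Proposition 1(a) applies to all these families.

Poincaré duality identifies $H_d(U_t,\mathbb Q)$ with $H^d_c(U_t,\mathbb Q)$, and we use the Hodge structure of the latter. For the integration pairing we have
$$F^0H^d_c=H^d_c,\qquad F^{k+1}H^d_c=(F^{d-k}H^d)^\perp.\tag{10}$$
The same relations hold in the limit at a puncture.

Let $\mathbf H$ be the direct sum of the variations $H^d_c(U_t,\mathbb Q)$ over all summands of $f$; the dimension $d$ may depend on the summand. The tori $T_t$ define a flat section $\gamma$ of $\mathbf H$ on a punctured disc about $0$. By (7),
$$f(t)=\langle\gamma,\omega(t)\rangle$$
for a single-valued algebraic section $\omega$ of the dual vector bundle.

The description of a diagonal by a vanishing torus of extreme weight goes back to Deligne [De3] and Christol [Ch]. Harder and Kramer-Miller [HK] use monodromy at the origin to bound the number of variables in a diagonal. We need this idea in the following form.

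**Lemma 4.** *There are subvariations $\mathbf K\subset\mathbf E\subset\mathbf H$ such that $\gamma$ is a section of $\mathbf E$, the section $\omega$ annihilates $\mathbf K$, and $\mathbf L=\mathbf E/\mathbf K$ has weights at most $h(f)-1$.*

*Proof.* Consider one summand. In the coordinates (6), its family extends smoothly across $u=0$, with special fibre $(\mathbb C^*)^d$. The specialization map
$$\mathbb Q(0)=H^d_c\bigl((\mathbb C^*)^d\bigr)\longrightarrow\psi_0H^d_c(U_t)$$
is a morphism of mixed Hodge structures. Indeed, it is the natural map from the fibre at $u=0$ to nearby cycles, applied to the direct image with compact supports [Sa2]. The torus $|y_1|=\dots=|y_d|=1$ lies in every fibre with $u$ small, including $u=0$. So this map sends its class to the class of $T_t$. Summing over the summands, we see that $\mathbb Q\gamma$ is a substructure of $\psi_0\mathbf H$ isomorphic to $\mathbb Q(0)$.

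Put $h=h(f)$. Let $\mathbf E$ be the local system generated by $\gamma$, and let $\mathbf K$ be the one generated by $N^h\psi_0\mathbf E$. Both are subvariations by Lemma 3.

The map $\delta\mapsto\langle\delta,\omega\rangle$ commutes with monodromy and sends the fibre of $\mathbf E$ into the span of the branches of $f$. On that span $N^h=0$. Hence the map vanishes on $N^h\psi_0\mathbf E$, and therefore on $\mathbf K$.

Let $w$ be the highest weight of $\mathbf L$; it is non-negative, as are all weights of $\mathbf H$. The non-zero quotient $\operatorname{Gr}^W_w\mathbf L$ is generated by the image of $\gamma$. So the weight $0$ occurs in its limit at the origin, and Proposition 1(d) gives $N^w\ne0$ there. Since $N^h=0$ on $\psi_0\mathbf L$, we conclude that $w\le h-1$. $\square$

## 4. Saito's filtration and the dominant singularity

We now compare the Hodge filtration at $t=\rho$ with the growth of the integrals (7). The principle that asymptotics of integrals detect this filtration is due to Varchenko [Va]. Our hypersurfaces may have arbitrary singularities, so we use Saito's mixed Hodge modules.

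**Proposition 2.**

(a) ([Sa3], [MP, Theorem B]) *Let $D=\sum D_\alpha$ be a reduced divisor on a smooth complex variety. Let $F_k$ be the Hodge filtration of $\mathcal O(*D)$, indexed so that $F_k=\mathcal O((k+1)D)$ when $D$ is smooth and $k\ge0$. Then*
$$F_k\mathcal O(*D)\subset\sum_{k_\alpha\ge0,\ \sum k_\alpha=k}\mathcal O\Bigl(\sum_\alpha(k_\alpha+1)D_\alpha\Bigr).$$

(b) ([Sa1, §3.2], [Sa2]) *Let $(\mathcal M,F)$ underlie a mixed Hodge module on a disc with coordinate $\tau$, smooth outside $\tau=0$. Let $V^\beta$ be its $V$-filtration, with $\tau\partial_\tau-\beta$ nilpotent on $V^\beta/V^{>\beta}$. For $\beta>-1$, restriction identifies $V^\beta$ with the sections on the punctured disc whose flat coordinates are $O(|\tau|^{\beta-\varepsilon})$ in sectors, for every $\varepsilon>0$. Such a section lies in $F_k\mathcal M$ whenever its restriction does. The limit Hodge filtration is the one induced on*
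$$\bigoplus_{-1<\beta\le0}V^\beta/V^{>\beta}.$$

Part (a) follows by induction from Saito's inclusion $F_k\mathcal O(*D)\subset\mathcal O((k+1)D)$ and the subadditivity theorem of Mustaţă and Popa. In terms of filtrations, the latter says that, for $D'+D''$ reduced,
$$F_k\mathcal O(*(D'+D''))\subset\sum_{i+j=k}F_i\mathcal O(*D')\cdot F_j\mathcal O(*D'').$$

Put $\tau=\rho-t$ and consider one of the families $U_t$.

**Lemma 5.** *Let $k\ge0$ and $\beta>-1$. Let $\sigma\in V^\beta$ be a section of $F^{d-k}H^d(U_t)$ on a small punctured disc about $\rho$. Then $\sigma$ is a finite linear combination of the classes of the forms $\omega_{e,\kappa}$ with $|\kappa|\le k$, with coefficients holomorphic at $\rho$.*

*Proof.* Put $X=\mathbb A^1\times(\mathbb C^*)^d$ and $\overline X=\mathbb A^1\times(\mathbb P^1)^d$. Let $\pi\colon\overline X\to\mathbb A^1$ be the projection. Let $D$ be the reduced divisor complementary to the total space $U$ of the family. The Gauss–Manin module
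$$\mathcal M=R^d\pi_*\bigl(\Omega^\bullet_{\overline X/\mathbb A^1}\otimes\mathcal O(*D)\bigr)$$
underlies a mixed Hodge module [Sa2]. Its filtration step $F_k\mathcal M$ is the image of
$$R^d\pi_*\bigl(\Omega^\bullet_{\overline X/\mathbb A^1}\otimes F_{k-d+\bullet}\,\mathcal O(*D)\bigr).$$
Outside finitely many points, this step is $F^{d-k}H^d(U_t)$. By Proposition 2(b), $\sigma$ belongs to the analytic stalk of $F_k\mathcal M$ at $\rho$.

Restrict both complexes from $\overline X$ to $X$. This does not change $\mathcal M$, which in either case is the relative de Rham cohomology of $U$. Since $X$ is affine, every algebraic section of $F_k\mathcal M$ is then represented by a relative $d$-form with coefficient in $\Gamma(X,F_k\mathcal O(*D))$.

Every component $D_\alpha$ of $D\cap X$ lies in the divisor of some $Q_{i(\alpha)}$. Hence on $X$
$$\sum_\alpha(k_\alpha+1)D_\alpha\le\operatorname{div}(Q_0\cdots Q_s)+\sum_\alpha k_\alpha\operatorname{div}Q_{i(\alpha)}.$$
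By Proposition 2(a), the representing form is a $\mathbb C[t]$-linear combination of the $\omega_{e,\kappa}$ with $|\kappa|\le k$. Passing to the analytic stalk proves the lemma. $\square$

*Proof of Theorem 2.* We have $0<\rho<\infty$ by Section 2. Put $h=h(f)$ and suppose, for a contradiction, that
$$a_n=o(\rho^{-n}n^{-h/2}).\tag{11}$$
The summands (5) have non-negative coefficients, so each of them satisfies the same estimate. By Lemma 2, all the series (7) converge for $|t|<\rho$.

Continue $\gamma$ along a path in $S\cap\{|t|<\rho\}$ to the real interval just left of $\rho$. The identities (7) persist for the continued cycles. From now on $N$ refers to the monodromy at $\rho$. Decompose
$$\gamma=\sum_{-1<\beta\le0}\gamma_\beta\qquad\text{in }\psi_\rho\mathbf H\otimes\mathbb C,$$
where $\gamma_\beta$ lies in the generalized eigenspace for $e^{2\pi i\beta}$. Put $p(\beta)=\lfloor h/2-\beta\rfloor$. We claim that
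$$N^j\gamma_\beta\in F^{p(\beta)}\qquad\text{if }\beta<0,\ j\ge0,\quad\text{or if }\beta=0,\ j\ge1.\tag{12}$$

It suffices to prove this in each summand of $\mathbf H$. If $p(\beta)=0$, it follows from (10). Otherwise put $k=p(\beta)-1\ge0$, so that $k-h/2\le-\beta-1$. By Lemma 2, each series (7) with $|\kappa|\le k$ has coefficients $o(\rho^{-n}n^{-\beta-1})$. As $\tau\to+0$, its sum is therefore
$$o(\tau^\beta)\quad\text{if }\beta<0,\qquad o\bigl(\log(1/\tau)\bigr)\quad\text{if }\beta=0.\tag{13}$$

In the limit of $H^d(U_t)$, take any $\sigma_0\in F^{d-k}(V^\beta/V^{>\beta})$. Lift it to a section $\sigma\in F^{d-k}\cap V^\beta$. By Lemma 5, the period $\langle\gamma,\sigma\rangle$ also satisfies (13). On the other hand, its expansion at the regular singular point is
$$\langle\gamma,\sigma\rangle=\tau^\beta\sum_{j\ge0}\frac1{j!}\Bigl(\frac{\log\tau}{2\pi i}\Bigr)^j\langle N^j\gamma_\beta,\sigma_0\rangle+O(\tau^{\beta+\varepsilon})$$
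for some $\varepsilon>0$. Comparing with (13), we find $\langle N^j\gamma_\beta,\sigma_0\rangle=0$ for all $j$ listed in (12). The vector $N^j\gamma_\beta$ also pairs to zero with every $V^{\beta'}/V^{>\beta'}$ for $\beta'\in(-1,0]$, $\beta'\ne\beta$. So (12) follows from (10).

All the vectors $N^j\gamma_\beta$ lie in $\psi_\rho\mathbf E\otimes\mathbb C$, because $\mathbf E$ is stable under monodromy. Hence (12) holds for the image $\delta$ of $\gamma$ in $\psi_\rho\mathbf L$, where $\mathbf L$ is the variation of Lemma 4.

In a mixed Hodge structure of weights less than $p+p'$, one has
$$F^p\cap\overline{F^{p'}}=0,\tag{14}$$
as is seen on the graded pieces of the weight filtration. We apply this twice.

First suppose that $\delta_\beta\ne0$ for some $\beta<0$. Let $v=N^j\delta_\beta$ be the last non-zero iterate. It lies in $\ker N$, which has weights at most $h-1$ by (9) and Lemma 4. Since $\delta$ is rational, $\overline v=N^j\delta_{-1-\beta}$. So (12) gives
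$$v\in F^{p(\beta)}\cap\overline{F^{p(-1-\beta)}}.$$
But
$$p(\beta)+p(-1-\beta)=\lfloor h/2-\beta\rfloor+\lfloor h/2+1+\beta\rfloor\ge h,$$
which contradicts (14). Therefore $\delta=\delta_0$.

Next suppose that $N\delta\ne0$. Let $v=N^j\delta$, $j\ge1$, be the last non-zero iterate. It is a rational vector in $\ker N\cap\operatorname{im}N$, which has weights at most $h-2$. By (12) it lies in $F^{p(0)}$, and $2p(0)\ge h-1$. This again contradicts (14).

Thus $\delta$ is invariant under the monodromy at $\rho$. Since $\omega$ annihilates $\mathbf K$, the function $f=\langle\delta,\omega\rangle$ is single-valued on a punctured disc about $\rho$. The singularity is regular, so $f$ is meromorphic at $\rho$. By (11), $f=o(1/\tau)$ as $\tau\to+0$, so $f$ is holomorphic there. This contradicts Pringsheim's theorem, by which a power series with non-negative coefficients is singular at $t=\rho$. $\square$

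*Proof of Theorem 1.* An algebraic function has $h(f)=1$, which gives (a).

For (b), put $\theta=t\,d/dt$ and $\mathcal L=\sum_jp_j(\theta)\,t^j$. By (3), $\mathcal Lf$ is a polynomial. So each branch of $f$ near $0$ differs from the original power series by a solution of $\mathcal Ly=0$. By the method of Frobenius, the formal solutions in $t^\lambda\mathbb C((t))[\log t]$ form a space of dimension at most the number of roots of $p_0$ in $\lambda+\mathbb Z$, hence at most $h$. This space is stable under differentiation with respect to the symbol $\log t$. Its elements therefore have degree less than $h$ in $\log t$. Thus $h(f)\le h$, and Theorem 2 applies.

Finally, $\sum C_nt^n=(1-\sqrt{1-4t})/(2t)$ is algebraic, while $C_n4^{-n}\sqrt n\to0$. By (a), the Catalan numbers are not a positive binomial sum. $\square$

The theorems restrict only the dominant growth of a sequence. For instance,
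$$4^n+C_n=\binom{2n}n+\sum_{k\ne n-1}\binom{2n}k$$
is a positive binomial sum. They also leave undecided the sequences lying exactly on the bound. Chebyshev's factorial ratio is one of these: its generating function is algebraic [RV], and it has order $\rho^{-n}n^{-1/2}$.

**Problem 2.** *Is $\dfrac{(30n)!\,n!}{(15n)!\,(10n)!\,(6n)!}$ a positive binomial sum?*
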